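\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\mmid}{\,\|\,}
\newcommand{\D}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sS}{\mathscr S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}

\begin{document}
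\title{The Query Complexity of First-Order Stationarity\\ in Non-Log-Concave Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi\propto\exp(-V)$ be a density on $\R^d$ with $L$-Lipschitz $\nabla V$, and suppose that we are given one sample from a law whose KL divergence from $\pi$ is at most $K_0$. We show that $\lceil LK_0/\eps\rceil\,(d+K_0+L/\eps)^{o(1)}$ gradient queries suffice to output a sample with relative Fisher information at most $\eps$. Earlier bounds carry a fixed power of $d$. We also prove that this rate is optimal up to the subpolynomial factor. For small $\eps$, every algorithm needs $\Omega(LK_0/(\eps\ln^2(L/\eps)))$ queries once $d\gtrsim\ln(L/\eps)$ and $K_0\gtrsim\ln^2(L/\eps)$. For $\eps\ge L$, the lower bound is $\Omega(LK_0/\eps)$ and holds already in dimension ten. The same construction shows that gradient descent is optimal for finding stationary points of smooth functions on $\R^{10}$.
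\end{abstract}

\section{Introduction}

We study sampling from $\pi\propto\exp(-V)$ on $\R^d$ when nothing is known about $V$ except that its gradient is $L$-Lipschitz. Guarantees in total variation are then out of reach. Balasubramanian, Chewi, Erdogdu, Salim and Zhang~\cite{BCESZ} proposed a tractable goal instead: output a sample whose law $\mu$ has small \emph{relative Fisher information},
\[
\FI(\mu\mmid\pi):=\E_\mu\bigl[\norm{\nabla\ln(\mu/\pi)}^2\bigr]\le\eps\,.
\]
This quantity is the squared norm of the Wasserstein gradient of $\KL(\cdot\mmid\pi)$~\cite{JKO}, so $\mu$ is an approximate stationary point. Their main theorem states that averaged Langevin Monte Carlo (LMC), started from $\mu_0$ with $\KL(\mu_0\mmid\pi)\le K_0$, reaches this goal in $O(L^2dK_0/\eps^2)$ steps.

Optimization suggests a much smaller answer. Gradient descent finds a point with $\norm{\nabla f}^2\le\eps$ in $O(L\Delta/\eps)$ steps, where $\Delta$ is the initial gap, and this is optimal in high dimension~\cite{CDHS}. The corresponding rate for sampling would be $LK_0/\eps$.

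On the algorithmic side, Chewi and Wibisono~\cite{CW} obtained $\widetilde O(\sqrt d\,LK_0/\eps)$ by reducing the problem, through the proximal sampler~\cite{LST,CCSW}, to log-concave sampling with high accuracy in R\'enyi divergence. The power of $d$ was lowered in~\cite{CCRZ}, and high-accuracy samplers now reach $d^{1/5}$~\cite{CCLZ}. Recently, OpenAI~\cite{OAI} showed that $d^{o(1)}$ queries suffice for well-conditioned log-concave sampling, and Guo et al.~\cite{GYHLTC} extended this to targets satisfying functional inequalities. These two guarantees are in total variation, so the reduction of~\cite{CW} does not apply to them.

Less is known about lower bounds, which were the first open question of~\cite{BCESZ}. Chewi, Gerber, Lee and Lu~\cite{CGLL} proved the bound $\Omega(K_0/d)$ at the accuracy $\eps=Ld$, in dimension roughly between $K_0^{2/3}$ and $K_0$, and the bound $(L/\eps)^{1-o(1)}$ for $K_0=1$. The lower bound of Zhou and Suzuki under a log-Sobolev inequality~\cite[Theorem 2]{ZS} sharpens the latter to $\Omega(L/\eps)$, for $K_0=\ln4$ and $d\gtrsim\ln^2(L/\eps)$. The dependence on $K_0$ at small $\eps$ was left open in~\cite{CGLL}. It matters, since $K_0$ is typically of order $d$.

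We show that the complexity is $LK_0/\eps$ up to subpolynomial factors. In the standard regime $K_0\asymp d$ and $\eps\le L$, with $d\gtrsim\ln^2(e+L/\eps)$, it is $(Ld/\eps)^{1+o(1)}$, whereas the bound of~\cite{BCESZ} is $(Ld/\eps)^2$.

\subsection{Paper organization and contributions}

Section~\ref{scn:intuition} explains the rate informally, and Section~\ref{scn:prelim} fixes the oracle model. Section~\ref{scn:main} states the main results.
\begin{itemize}
\item We give an upper bound with no polynomial dependence on the dimension (Theorem~\ref{thm:upper}). The new ingredient is a reduction that needs only a total variation guarantee from the log-concave sampler. The sampler itself is that of~\cite{OAI,GYHLTC}.
\item We prove a nearly matching lower bound, jointly in $K_0$ and $\eps$ (Theorem~\ref{thm:lower}). Its proof is self-contained, and the dimension that it needs does not grow with $K_0$.
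\end{itemize}
Section~\ref{scn:applications} gives three consequences.
\begin{itemize}
\item Gradient descent is optimal for unconstrained non-convex optimization in every dimension $d\ge10$ (Section~\ref{scn:opt}).
\item We obtain total variation guarantees under a Poincar\'e inequality from a start with bounded KL divergence (Section~\ref{scn:poincare}).
\item The subpolynomial factor in Theorem~\ref{thm:upper} cannot be replaced by a polylogarithmic one (Section~\ref{scn:polylog}).
\end{itemize}
Section~\ref{scn:conclusion} lists the remaining gaps. Proofs are in the appendices.

\section{Interpretation of the rate}\label{scn:intuition}

This section is informal, and the proofs do not rely on it. The Langevin diffusion dissipates KL divergence at rate $\FI$, so it becomes $\eps$-stationary on average within time $K_0/\eps$. The rate $LK_0/\eps$ says that each interval of length $1/L$ costs about one query. A hard instance must force an algorithm to pay for essentially all of these intervals. Take $L=1$. Our instance combines three features.
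\begin{enumerate}
\item \emph{Doors.} Consider a flat three-dimensional room of volume $N$ with a hidden exit of unit size. The diffusion leaves at rate about $1/N$, so any law confined to the room has Fisher information $\gtrsim1/N$. An algorithm needs about $N$ queries to find the exit. This is a version of the hidden bump of~\cite{CGLL}.
\item \emph{A long valley.} To gain the factor $K_0$, we place about $K_0$ rooms along a descending random path. Hidden random paths are classical in lower bounds for local search~\cite{Ald,BM}. The obstacle is that a valley of depth $T$ in a smooth function has width at least $\sqrt T$, so it can be followed in long strides.
\item \emph{Nested basins.} We cover the path by wide basins whose floors slope uphill. Inside a basin, the valley is shallow relative to the floor, and hence narrow. It leaves the basin at a random place and leads to the next basin, which is hidden too. Repeating this at $O(\ln\ln T)$ scales forces unit strides, while the passages between basins take up only a small fraction of the total depth.
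\end{enumerate}

\section{Preliminaries}\label{scn:prelim}

\begin{assumption}\label{as:smooth}
The potential $V:\R^d\to\R$ is twice continuously differentiable, $\nabla V$ is $L$-Lipschitz, and $\int\exp(-V)<\infty$.
\end{assumption}

As in~\cite{BCESZ}, we set $\FI(\mu\mmid\pi):=4\int\norm{\nabla\psi}^2\,\D\pi$ if $\psi=\sqrt{\D\mu/\D\pi}$ belongs to $H^1(\pi)$, and $\FI(\mu\mmid\pi):=\infty$ otherwise. Smooth compactly supported functions are dense in $H^1(\pi)$. The letters $c,C$ denote positive universal constants.

An algorithm knows $(d,L,K_0,\eps)$ and receives one sample from a law $\mu_0$ with $\KL(\mu_0\mmid\pi)\le K_0$. It may be randomized, and it may adaptively query $x\mapsto(V(x),\nabla V(x))$. Computation between queries is free. Let $\sQ$ be the least worst-case number of queries with which it can guarantee $\FI(\mu\mmid\pi)\le\eps$ for its output law $\mu$, for all such $V$ and $\mu_0$. By rescaling space, $\sQ$ depends only on $(d,K_0,\eps/L)$. It is non-decreasing in $d$, because one can append Gaussian coordinates and the Fisher information relative to a product measure decreases under marginalization.

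Similarly, let $\sS(d,\delta)$ be the worst-case query complexity of sampling within total variation $\delta$ from $\exp(-U)$, over $U\in C^2(\R^d)$ with $I\preceq\nabla^2U\preceq2I$ and $\nabla U(0)=0$. We use three results from the literature.
\begin{enumerate}
\item[(F1)] \cite[Theorem 1]{CW}. Let $0<h<1/L$. From $X_0\sim\mu_0$, the ideal proximal sampler draws $Y_k\sim\mathcal N(X_{k-1},hI)$, and then draws $X_k$ from the density proportional to $\exp(-V-\norm{\cdot-Y_k}^2/(2h))$. The average $\mu$ of the laws of $X_1,\dots,X_N$ satisfies $\FI(\mu\mmid\pi)\le K_0/(h\,(1-Lh/2)\,N)$.
\item[(F2)] \cite[Theorem 3]{GYHLTC}, which builds on~\cite{OAI}, specialized to condition number $2$. For every $\nu>0$ there is $C_\nu$ such that $\sS(d,\delta)\le C_\nu\,(d+1/\delta)^\nu$ for all $d$ and all $\delta<1/4$. Only gradients are queried. (The case $d=1$ follows by padding.)
\item[(F3)] \cite[Theorem 1]{ZS}. For all large $d$, we have $\sS(d,1/10)\ge\exp(c\ln^{1/3}d)$.
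\end{enumerate}

Both main results use the following tail bound, whose proof uses an exponential weight in the manner of Agmon~\cite{Agm}.

\begin{lemma}\label{lem:tail}
Under Assumption~\ref{as:smooth}, for every probability measure $\mu$ and every $r\ge\sqrt{8Ld}$,
\[
\E_\mu\bigl[\norm{\nabla V}^2\,\one\{\norm{\nabla V}\ge r\}\bigr]\le4\,\FI(\mu\mmid\pi)+4Ld\exp\Bigl(-\frac{r^2}{16L}\Bigr)\,.
\]
\end{lemma}

\section{Main results}\label{scn:main}

\begin{theorem}[upper bound]\label{thm:upper}
Let $K_0\ge1$, $\eps>0$ and $\Lambda:=d+K_0+L/\eps$. Then
\[
\sQ\le C\,\Bigl\lceil\frac{LK_0}{\eps}\Bigr\rceil\,\bigl\{\sS\bigl(d,(C\Lambda)^{-12}\bigr)+\ln\Lambda\bigr\}\,.
\]
In particular, for every $\nu>0$ there is $C_\nu$ such that
\[
\sQ\le C_\nu\,\Bigl\lceil\frac{LK_0}{\eps}\Bigr\rceil\,\Bigl(d+K_0+\frac L\eps\Bigr)^\nu\,.
\]
\end{theorem}

The algorithm has three steps.
\begin{enumerate}
\item Run the proximal sampler with approximate conditional draws, and pick a uniformly random iterate.
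\item If its gradient is very large, replace it by the best iterate of gradient descent from the initial point.
\item Add a small Gaussian vector.
\end{enumerate}
Gaussian post-processing was used in~\cite{CGLL,CW} together with $\chi^2$ or R\'enyi bounds. Step 2 and Lemma~\ref{lem:tail} allow us to work with total variation alone. Unlike~\cite{CW}, we need neither a proximal oracle nor a R\'enyi bound on $\mu_0$, and the query bound holds on every run.

\begin{theorem}[lower bound]\label{thm:lower}
There are universal constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $d\ge10$, $\eps\ge L$ and $K_0\ge C\eps/L$, then $\sQ\ge c\,LK_0/\eps$.
\item[(ii)] Let $\ell:=\ln(e+L/\eps)$ and $H:=\ell^2\exp(C\ell/d)$. If $d\ge14$, $\eps\le L$ and $K_0\ge CH$, then
\[
\sQ\ge\frac cH\,\frac{LK_0}{\eps}\,.
\]
\end{enumerate}
Both bounds hold even if $\mu_0$ is known to the algorithm and satisfies $\D\mu_0/\D\pi\le\exp(K_0)$.
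\end{theorem}

\begin{remark}
If $d\ge\ell$, then $H\lesssim\ell^2$. If $d\to\infty$ at any speed, then $H=(e+L/\eps)^{o(1)}$ as $\eps/L\to0$. In both cases, the two theorems match up to a factor $\Lambda^{o(1)}$. The range of smaller $K_0\ge\ln4$ is covered up to logarithms by the result of~\cite{ZS} mentioned in the introduction, when $d\gtrsim\ell^2$. For $\eps\ge2Ld$, averaged LMC with step size $1/(8L)$ needs only $O(LK_0/\eps)$ queries~\cite{BCESZ}, so part (i) is sharp up to a constant there.
\end{remark}

\section{Applications}\label{scn:applications}

\subsection{Stationary points in fixed dimension}\label{scn:opt}

The lower bound of~\cite{CDHS} for finding stationary points needs a dimension polynomial in $1/\eps$. Whether the same rate holds in low dimension, for instance for $d\asymp\ln(1/\eps)$, is discussed as an open problem in~\cite{CGLL,CW}; see also~\cite{BM,CBS}. For the unconstrained problem, constant dimension is enough.

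\begin{corollary}\label{cor:opt}
Let $d\ge10$ and $L\Delta/\eps\ge C$. Consider a randomized algorithm that queries values and gradients. Suppose that for every $f\in C^2(\R^d)$ with $L$-Lipschitz gradient and $f(0)-\inf f\le\Delta$, it outputs $x$ with $\norm{\nabla f(x)}^2\le\eps$ with probability at least $1/2$. Then it makes at least $c\,L\Delta/\eps$ queries in the worst case.
\end{corollary}

Faster algorithms exist on the unit cube in any fixed dimension~\cite{Vav,BM}, and on $\R^2$~\cite{HZ}. There is no conflict with the former, because our instance has diameter of order $\Delta/\sqrt\eps$.

\subsection{Sampling under a Poincar\'e inequality}\label{scn:poincare}

If $\pi$ satisfies a Poincar\'e inequality with constant $C_{\mathsf{PI}}$, then $\norm{\mu-\pi}_{\rm TV}^2\le4C_{\mathsf{PI}}\,\FI(\mu\mmid\pi)$ by~\cite[Theorem 3.1]{GLWY}. Theorem~\ref{thm:upper} therefore gives the following.

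\begin{corollary}
In this setting, squared total variation distance $\eps$ is reached with
\[
C_\nu\,\lceil C_{\mathsf{PI}}LK_0/\eps\rceil\,(d+K_0+C_{\mathsf{PI}}L/\eps)^\nu
\]
gradient queries, for every $\nu>0$.
\end{corollary}

The bound of~\cite{GYHLTC} has better dependence on $\eps$, but it requires a start with bounded R\'enyi divergence.

\subsection{The subpolynomial factor is necessary}\label{scn:polylog}

One might hope that $\sQ\le\lceil LK_0/\eps\rceil\operatorname{polylog}(\Lambda)$. This is false, as one sees by combining (F3) with the restart argument of~\cite{CW}.

\begin{proposition}\label{prop:polylog}
For every large $d$ there is $K_0\in[1,50d]$ such that $\sQ\ge\exp(c\ln^{1/3}d)$ at accuracy $\eps=LK_0/50$.
\end{proposition}

\section{Conclusion and open questions}\label{scn:conclusion}

We have determined the query complexity of first-order stationarity in sampling up to subpolynomial factors, outside of very low dimension. The following gaps remain.
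\begin{enumerate}
\item (upper bound) Can $\Lambda^{o(1)}$ be replaced by $d^{o(1)}\operatorname{polylog}(\Lambda)$? This would follow from a high-accuracy version of (F2). Without one, the bounds of~\cite{CW,CCRZ} may be smaller than ours when $L/\eps$ or $K_0$ is superpolynomial in $d$. Also, (F2) controls queries and not running time.
\item (lower bound) We do not know whether the loss $H$ is real, or what happens in dimensions below ten.
\item (constrained optimization) Corollary~\ref{cor:opt} does not address the unit cube in logarithmic dimension.
\end{enumerate}

\appendix

\section{Proof of the tail bound}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
By rescaling, take $L=1$. Let $u:=\norm{\nabla V}^2$ and $\omega:=\min\{1,e^{(u-r^2)/8}\}$. The vector field $\omega\nabla V$ is locally Lipschitz, and almost everywhere
\[
\operatorname{div}(\omega\nabla V)\le\omega d+\tfrac18\,\omega\,\norm{\nabla u}\,\norm{\nabla V}\le\omega\,(d+u/4)\,.
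\]
For $\psi\in C_c^\infty$, integration by parts and Young's inequality give
\[
\int\psi^2\,\{\omega u-\operatorname{div}(\omega\nabla V)\}\,\D\pi=2\int\psi\,\omega\,\langle\nabla\psi,\nabla V\rangle\,\D\pi\le\frac14\int\psi^2\omega u\,\D\pi+4\int\norm{\nabla\psi}^2\,\D\pi\,.
\]
Hence $\int\psi^2\,\omega\,(u/2-d)\,\D\pi\le4\int\norm{\nabla\psi}^2\,\D\pi$. If $u\ge4d$, then $u/2-d\ge u/4$. If $u<4d$, then $\omega\le e^{-r^2/16}$. So
\[
\omega\,(u/2-d)\ge\tfrac u4\,\one\{u\ge r^2\}-d\,e^{-r^2/16}\,.
\]
Let $\psi\to\sqrt{\D\mu/\D\pi}$ in $H^1(\pi)$ and apply Fatou's lemma.
\end{proof}

\section{Proof of the upper bound}

Throughout this appendix, $L=1$. Let $\Phi(x):=x-\frac12\nabla V(x)$, and let $x^{[N]}$ be the point with the smallest gradient among $x,\Phi(x),\dots,\Phi^{N-1}(x)$.

\begin{lemma}\label{lem:gd}
If $X\sim\rho$ and $\sB$ is any event on the same probability space, then
\[
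\E\bigl[\norm{\nabla V(X^{[N]})}^2\,\one_\sB\bigr]\le4d\,\Pr(\sB)+\frac{4\,(\KL(\rho\mmid\pi)+1)}N\,.
\]
\end{lemma}

\begin{proof}
Let $G:=V-V\circ\Phi^N$. Each step lowers $V$ by at least $\frac14\norm{\nabla V}^2$, so $\norm{\nabla V(x^{[N]})}^2\le4G(x)/N$. The map $\Phi$ is a diffeomorphism with Jacobian determinant at least $2^{-d}$, so a change of variables gives $\E_\pi e^G\le2^{dN}$. By the Donsker--Varadhan inequality, $\E_\rho(G-dN)_+\le\KL(\rho\mmid\pi)+\ln2$. Now use $G\,\one_\sB\le dN\,\one_\sB+(G-dN)_+$.
\end{proof}

The next lemma shows that, after smoothing, the Fisher information is stable under rare changes of the sample.

\begin{lemma}\label{lem:stability}
Let $q,\tau\in(0,1]$. Let $X\sim\mu$, where $\mu$ has a positive $C^1$ density. Let $X'\sim\mu'$ agree with $X$ outside an event $\sB$ with $\Pr(\sB)\le q$. Then
\[
\FI\bigl(\mu'*\mathcal N(0,\tau I)\bigm\|\pi\bigr)\le C\,\Bigl\{\FI(\mu\mmid\pi)+d\tau+\frac{d\sqrt q}\tau+\E\bigl[\norm{\nabla V(X')}^2\,\one_\sB\bigr]\Bigr\}\,.
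\]
\end{lemma}

\begin{proof}
Assume that the right side is finite. Let $\xi$ be an independent standard Gaussian vector, and set
\[
Z:=X+\sqrt\tau\,\xi\,,\qquad S:=\nabla V(Z)-\xi/\sqrt\tau\,.
\]
Define $Z',S'$ from $X'$ with the same $\xi$, and let $p,p'$ be the densities of $Z,Z'$. Differentiating the Gaussian kernel gives $\nabla\ln(p/\pi)(Z)=\E[S\mid Z]$, and likewise with primes. Differentiating $\mu$ instead gives $\nabla\ln p(Z)=\E[\nabla\ln\mu(X)\mid Z]$. By Jensen's inequality and smoothness,
\begin{equation}\label{eq:smoothed}
\FI(p\mmid\pi)\le2\,\FI(\mu\mmid\pi)+2d\tau\,.
\end{equation}

Split the densities according to $\sB^{\mathsf c}$ and $\sB$, as $p=p_0+p_1$ and $p'=p_0+p_1'$. Let $j_0,j_1,j_1'$ be the densities of the vector measures
\[
\E[S\one_{\sB^{\mathsf c}};Z\in\cdot]\,,\qquad\E[S\one_\sB;Z\in\cdot]\,,\qquad\E[S'\one_\sB;Z'\in\cdot]\,.
\]
Then $\FI(p\mmid\pi)=\int\norm{j_0+j_1}^2/p$, and by Cauchy--Schwarz
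\[
\FI(p'\mmid\pi)=\int\frac{\norm{j_0+j_1'}^2}{p_0+p_1'}\le\int\frac{\norm{j_0}^2}{p_0}+\E[\norm{S'}^2\one_\sB]\,.
\]
On $\{p_0\ge p_1\}$ we have $\norm{j_0}^2/p_0\le4\norm{j_0+j_1}^2/p+4\norm{j_1}^2/p_1$. The event $\sA:=\sB^{\mathsf c}\cap\{p_0(Z)<p_1(Z)\}$ has probability at most $\int p_1\le q$. Using Cauchy--Schwarz again,
\begin{equation}\label{eq:split}
\FI(p'\mmid\pi)\le4\,\FI(p\mmid\pi)+4\,\E[\norm S^2\one_\sB]+\E[\norm S^2\one_\sA]+\E[\norm{S'}^2\one_\sB]\,.
\end{equation}

We have $\norm S^2\le2\norm{\nabla V(X)}^2+8\norm\xi^2/\tau$, and likewise with primes. On any event of probability at most $q$, the expectation of $\norm\xi^2$ is at most $2d\sqrt q$. By Lemma~\ref{lem:tail} with $r^2=8d+16\ln(1/q)$, the expectation of $\norm{\nabla V(X)}^2$ on such an event is at most
\[
r^2q+4\,\FI(\mu\mmid\pi)+4dq\le4\,\FI(\mu\mmid\pi)+Cd\sqrt q\,.
\]
Insert these bounds and~\eqref{eq:smoothed} into~\eqref{eq:split}.
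\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
It suffices to reach Fisher information $C\eps$ and then rescale $\eps$. Note that $\Lambda\ge2$ and $1/\Lambda\le\eps$. Let $N:=\lceil K_0/\eps\rceil\le\Lambda^2$. Let $(X_k,Y_k)$ be the ideal proximal sampler with $h=1/3$, and let $X\sim\mu$ be a uniformly chosen iterate among $X_1,\dots,X_N$. By (F1), $\FI(\mu\mmid\pi)\le4\eps$. The chain preserves $\pi$, so each $X_k$ has KL divergence at most $K_0$. Lemma~\ref{lem:gd} with one step and smoothness then give
\begin{equation}\label{eq:moments}
\E\norm{\nabla V(X_k)}^2+\E\norm{\nabla V(Y_k)}^2\le C\Lambda\,.
\end{equation}

\emph{Step 1: approximate conditional draws.} Given $y$, the potential $U:=V+\frac32\norm{\cdot-y}^2$ satisfies $2I\preceq\nabla^2U\preceq4I$. Run $\lceil13\log_3\Lambda\rceil$ gradient steps of size $1/3$ from $y$. Each step contracts $\norm{\nabla U}$ by a factor $3$, so we reach a point $\bar x$ at which $b:=\nabla U(\bar x)$ satisfies $\norm b\le\Lambda^{-13}\norm{\nabla V(y)}$.

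The function $U-\langle b,\cdot\rangle$ is minimized at $\bar x$. After an affine change of variables, we can sample from its Gibbs law within total variation $\Lambda^{-12}$ using $\sS(d,\Lambda^{-12})$ queries. By the log-Sobolev and Pinsker inequalities, that law is within total variation $\norm b$ of the Gibbs law of $U$.

Run the proximal sampler from $X_0$ with these draws, and let $\widehat X$ be a uniformly chosen iterate. Couple the two chains optimally at each step for as long as they agree. The errors are then evaluated along the ideal chain, as in~\cite{GYHLTC}, and~\eqref{eq:moments} yields
\[
\Pr(\widehat X\ne X)\le N\,(\Lambda^{-12}+C\Lambda^{-13}\sqrt\Lambda)\le C\Lambda^{-10}\,.
\]

\emph{Step 2: safeguard.} Set $X':=\widehat X$ if $\norm{\nabla V(\widehat X)}^2\le\Lambda^9$, and $X':=X_0^{[N]}$ otherwise. Then $X'=X$ outside
\[
\sB:=\{\widehat X\ne X\}\cup\{\norm{\nabla V(X)}^2>\Lambda^9\}\,,
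\]
and $\Pr(\sB)\le C\Lambda^{-8}$ by~\eqref{eq:moments}. On $\sB$, either $X'=X_0^{[N]}$, or else $\widehat X\ne X$ and $\norm{\nabla V(X')}^2\le\Lambda^9$. By Lemma~\ref{lem:gd},
\[
\E\bigl[\norm{\nabla V(X')}^2\,\one_\sB\bigr]\le4d\,\Pr(\sB)+\frac{4\,(K_0+1)}N+C\Lambda^{-1}\le C\eps\,.
\]

\emph{Step 3: smoothing.} Output $X'+\mathcal N(0,\tau I)$ with $\tau:=\Lambda^{-2}$. With $q:=\min\{1,C\Lambda^{-8}\}$, we have $d\tau+d\sqrt q/\tau\le C/\Lambda$. So Lemma~\ref{lem:stability} bounds the Fisher information by $C\eps$. The number of queries is at most $CN\,\{\sS(d,\Lambda^{-12})+\ln\Lambda\}$. The second claim of the theorem follows from (F2).
\end{proof}

\section{Proof of the lower bound}

The construction has parameters $n\ge9$, $A\ge A_0$ and $T\ge20A^2$, where $A_0\ge160^8$ is a sufficiently large universal constant. We write $a\ll b$ when $a\le b/100$. Points of $\R^{n+1}$ are written $x=(t,y)$, and we call $t$ the \emph{time}. Let $\mathbf e:=(1,0)$.

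\subsection{The landscape}

\paragraph{Scales.} Set $E_{k_\star}:=T$ and $E_{k-1}:=E_k^{5/6}$, where $k_\star\ge1$ is determined by $A\le E_0<A^{6/5}$. Define
\[
w_k:=10E_k^{1/2}\,,\qquad\rho_k:=E_k^{3/4}\,,\qquad m_k:=10E_k^{9/10}\,.
\]
Then $w_k\ll\rho_k\ll m_k\ll E_k$. For $k\ge1$ we also have $m_{k-1}=10\rho_k$ and $w_k\ll\rho_{k-1}=E_k^{5/8}\ll\rho_k$.

\paragraph{Blocks.} A \emph{block} of level $k$ is an interval $J=[a,b)$ of length $E_k$, defined recursively. The \emph{root} is $[0,T)$, of level $k_\star$. If $k\ge1$, the \emph{children} of $J$ are the $\lfloor(E_k-8m_k)/E_{k-1}\rfloor$ consecutive intervals of length $E_{k-1}$ starting at $a+4m_k$. They lie in $[a+4m_k,b-4m_k)$. Blocks of level $0$ are \emph{leaves}. A block of level $k$ contains $M_k\le E_k$ leaves. Since the $E_k$ grow doubly exponentially, the total number of leaves satisfies
\begin{equation}\label{eq:leaves}
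M:=M_{k_\star}\ge\frac T{E_0}\prod_{k\ge1}\Bigl(1-\frac{8m_k+E_{k-1}}{E_k}\Bigr)\ge\frac T{A^2}\ge20\,.
\end{equation}

\paragraph{The path.} For each block $J$, let $\xi_J,\xi_J'$ be independent and uniform in the unit ball of $\R^n$. The root has center $0$. For a block $J$ of level $k$, with parent $J^+$ if it has one, define its \emph{center} and \emph{exit} by
\[
c_J:=c_{J^+}+\tfrac14\rho_{k+1}\,\xi_J\,,\qquad e_J:=c_J+\tfrac14\rho_k\,\xi_J'\,.
\]
Let $T^\star:=T-3m_{k_\star}$. We define a continuous path $\bar\gamma:(-\infty,T^\star]\to\R^n$, equal to $0$ at negative times, as follows. For each block $J=[a,b)$ of level $k$, the path moves linearly from its current position to $c_J$ during $[a,a+m_k]$, and linearly to $e_J$ during $[b-4m_k,b-3m_k]$. At all other times it rests. By induction on $k$,
\begin{equation}\label{eq:near}
\norm{\bar\gamma(s)-c_J}\le\rho_k/3\qquad\text{for }s\in[a+m_k,b],\ s\le T^\star\,.
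\end{equation}
Since $m_{k-1}=10\rho_k$, the path is $\frac1{10}$-Lipschitz. Write $\gamma(s):=(s,\bar\gamma(s))$.

\paragraph{Basins and marked points.} For $J=[a,b)$ of level $k$, let $s_J:=a+2m_k$. The \emph{basin} of $J$ is the compact convex set
\[
Z_J:=\bigl\{(t,y):s_J\le t\le b-2m_k,\ \norm{y-c_J}\le\min(t-s_J,\rho_k)\bigr\}\,.
\]
It is a cylinder with a conical front, whose \emph{tip} is $\gamma(s_J)$. The set of \emph{marked points} is
\[
\cM:=\{(\gamma(s),s):s\le T^\star\}\cup\bigcup_J\,(Z_J\times\{s_J\})\,.
\]
The mark $s$ of $(p,s)\in\cM$ never exceeds the time of $p$. We say that $(p,s)$ is \emph{inside} $J$ if $s\in[a+3m_k,b-3m_k]$. Such a point lies on the path or in the basin of a proper descendant of $J$. So its time is in $[a+3m_k,b-3m_k]$, and by~\eqref{eq:near} it is within $\rho_k/2$ of the axis $\{y=c_J\}$. Therefore
\begin{equation}\label{eq:deep}
(p,s)\text{ inside }J\quad\Longrightarrow\quad B(p,w_k)\subseteq Z_J\,.
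\end{equation}
In particular, the basin of a block is contained in the basins of its ancestors. All balls are closed.

\paragraph{The function.} For a non-empty closed set $\cM'\subseteq\cM$, define
\[
g_{\cM'}(u):=\langle\mathbf e,u\rangle+\min_{(p,s)\in\cM'}\Bigl\{\frac12\norm{u-p}^2-2s\Bigr\}\,,\qquad\tilde f_{\cM'}(x):=\max_u\,\{g_{\cM'}(u)-\norm{u-x}^2\}\,.
\]
This is a Lasry--Lions regularization~\cite{LL}. Call the minimizers $(p,s)$ \emph{active} at $u$. The function $\norm\cdot^2-g_{\cM'}$ is $1$-strongly convex, and $\tilde f_{\cM'}(x)+\norm x^2$ is its conjugate evaluated at $2x$. Hence $\nabla\tilde f_{\cM'}$ is $2$-Lipschitz. By Danskin's theorem, the unique maximizer $\hat x$ is characterized by the inclusion in
\begin{equation}\label{eq:grad}
\nabla\tilde f_{\cM'}(x)=2\,(\hat x-x)\in\operatorname{conv}\{\mathbf e+\hat x-p:(p,s)\text{ active at }\hat x\}\,.
\end{equation}
Let $f_{\cM'}$ be the convolution of $\tilde f_{\cM'}$ with a fixed smooth probability density supported in $B(0,\frac1{100})$. It is smooth, with $2$-Lipschitz gradient. The map $g_{\cM'}\mapsto f_{\cM'}$ is monotone and commutes with adding constants.

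A marked point is \emph{visible} from $x$ (for $\cM'$) if it is active at $\hat x'$ for some $x'\in B(x,\frac1{100})$. Write $g:=g_\cM$ and $f:=f_\cM$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] Suppose that $\cM'\supseteq Z_J\times\{s_J\}$, where $J$ has level $k$. If a point inside $J$ is active at $u$, then $u\in Z_J$, and all points active at $u$ lie within $3\sqrt{E_k}$ of $u$. Moreover, a point inside $J$ is visible from $x$ only if it lies within $w_k$ of $x$.
\item[(b)] If a closed set $\cM''\subseteq\cM'$ contains all points visible from $x$ for $\cM'$, then $f_{\cM''}$ and $f_{\cM'}$ have the same value and gradient at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $(p,s)$ be inside $J$ and active at $u$. If $\norm{u-p}>w_k$, then~\eqref{eq:deep} gives
\[
\tfrac12\norm{u-p}^2-\tfrac12\operatorname{dist}(u,Z_J)^2\ge\tfrac12w_k^2>2\,(s-s_J)\,,
\]
which contradicts minimality. So $u\in Z_J$. Any active $(p',s')$ must do at least as well as $(u,s_J)$, and $s'\le\langle\mathbf e,u\rangle+\norm{u-p'}$. Hence $\frac12\norm{u-p'}^2\le2E_k+2\norm{u-p'}$, and so $\norm{u-p'}\le3\sqrt{E_k}$. If $u=\hat x'$, then~\eqref{eq:grad} gives $\norm{u-x'}\le\frac12(1+3\sqrt{E_k})$, and the last claim follows.

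(b) For each $x'\in B(x,\frac1{100})$, the two sets have the same active points at $\hat x'$. So $\hat x'$ satisfies~\eqref{eq:grad} for both, and the functions $\tilde f$ have the same value and gradient at $x'$.
\end{proof}

\subsection{Absence of stationary points}

Let $\cT:=B(\gamma(T^\star),w_{k_\star})$ be the \emph{terminal ball}.

\begin{lemma}\label{lem:nocrit}
If $x\notin\cT$, then $\norm{\nabla f(x)}>1/10$.
\end{lemma}

\begin{proof}
Write $\hat x=u=(t,y)$. The endpoint $(\gamma(T^\star),T^\star)$ is inside the root, so it is not active at $u$ by Lemma~\ref{lem:local}(a). For each active $(p,s)$, write $u-p=(\alpha,\eta)\in\R\times\R^n$. By~\eqref{eq:grad}, the vector $v=(v_t,v_y):=\nabla\tilde f_\cM(x)$ is an average of the vectors $(1+\alpha,\eta)$. It suffices to show $\norm v\ge1/7$, since mollification changes the gradient by at most $2/100$.

\emph{Step 1: two types of active points.} A \emph{path point} is one of the form $(\gamma(s),s)$; this includes the tips. Minimality with respect to moving $s$ in either direction gives the first of the inequalities
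\begin{equation}\label{eq:pathtype}
|\alpha+2|\le\frac{\norm\eta}{10}\,,\qquad g(u)+t=\frac{(\alpha+2)^2+\norm\eta^2}2-2\le\norm\eta^2-2\,,
\end{equation}
and the second follows from the first.

Every other active point is a \emph{basin point}: $p=(p_t,p_y)$ is the projection of $u$ onto some $Z_J$, and $p_t>s_J$. By rotational symmetry, $\eta$ is a non-negative multiple of $y-c_J$. We have $\langle u-p,\gamma(s_J)-p\rangle\le0$ and $\norm{p_y-c_J}\le p_t-s_J$. These give the first of the inequalities
\begin{equation}\label{eq:basintype}
\alpha\ge-\norm\eta\,,\qquad g(u)+t\ge2\alpha+\frac{\alpha^2+\norm\eta^2}2\ge-1\,,
\end{equation}
and the second follows because $t-s_J\ge\alpha$.

\emph{Step 2: alignment.} We claim that some unit vector $\theta$ satisfies $\langle\theta,\eta\rangle\ge\norm\eta/2$ for all active points.

Suppose first that all active basin points have $\eta=0$. By~\eqref{eq:pathtype}, any two active path points satisfy
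\[
\norm{\eta-\eta'}\le\frac{|s-s'|}{10}=\frac{|\alpha-\alpha'|}{10}\le\frac{\norm\eta+\norm{\eta'}}{100}\,,
\]
which proves the claim in this case.

Suppose now that an active basin point $p\in Z_J$ has $\eta\ne0$, where $J=[a,b)$ has level $k$. We show that every active $\eta$ is a non-negative multiple of $y-c_J$. Since $u\notin Z_J$, no point inside $J$ is active. If $J$ is the root, the remaining marked points belong to $Z_J$ or lie on its axis, and we are done.

Otherwise, $(p,s_J)$ is inside $J^+$. By Lemma~\ref{lem:local}(a), $u$ lies in the basins of all proper ancestors of $J$, so these contribute only $\eta=0$. Also, all active points lie within $w_{k+1}$ of $u$. Their times are therefore within $2w_{k+1}$ of $p_t$, and so they belong to $[a+m_k,b-m_k]$. This excludes the basins of blocks disjoint from $J$. Path points with $s\in[a+m_k,a+3m_k]$ lie on the axis of $Z_J$.

It remains to exclude path points with $s\ge b-3m_k$. If one were active, then $p_t\ge s_J+\rho_k$, and $\eta\ne0$ would force $\norm{y-c_J}>\rho_k$. But~\eqref{eq:near} would give $\norm{y-c_J}\le w_{k+1}+\rho_k/3$, a contradiction. This proves the claim.

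\emph{Step 3: conclusion.} By Step 2, the average of $\norm\eta$ is at most $2\norm{v_y}$. If only path points are active, then~\eqref{eq:pathtype} gives $v_t\le-1+\norm{v_y}/5$. If some basin point is active, then comparing~\eqref{eq:pathtype} with~\eqref{eq:basintype} shows that each active path point has $\norm\eta\ge1$. Hence all active points satisfy $1+\alpha\ge1-3\norm\eta$, and so $v_t\ge1-6\norm{v_y}$. In both cases $\norm v\ge1/7$.
\end{proof}

\subsection{Doors and the target distribution}

We use two random functions $F$. The \emph{plain} instance is $F:=f$ on $\R^{n+1}$. For it we set $N:=1$ and $L_0:=2$.

The \emph{gated} instance has an integer parameter $N\ge1$. The \emph{gap} of a leaf $J=[a,b)$ consists of the path points with marks in $(a+3m_0,b-3m_0)$. Let $\cM^\circ$ be $\cM$ with all gaps removed, and let $f^\circ:=f_{\cM^\circ}$. The gap of $J$ is inside $J$ and lies in $Z_J$, with marks at most $s_J+E_0$. Therefore $0\le f^\circ-f\le2E_0$. Since this difference is non-negative with $4$-Lipschitz gradient, its gradient has norm at most $4\sqrt{E_0}$. By Lemma~\ref{lem:local}, it vanishes unless $t\in[a+2m_0,b-2m_0]$ for some leaf $[a,b)$.

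Let $\varrho:=(160N)^{1/3}$, and let the \emph{doors} $\zeta_J$, one for each leaf, be independent and uniform in $B(0,\varrho)\subset\R^3$. Fix a smooth, radial, radially non-increasing $\chi:\R^3\to[0,1]$ that equals $1$ on $B(0,1)$ and $0$ outside $B(0,2)$. Fix a smooth convex $\varphi$ with $\varphi=0$ on $(-\infty,0]$ and $\varphi'=1$ on $[1,\infty)$, and let $W(z):=\varphi(\norm z-\varrho)$. On $\R^{n+1}\times\R^3$, define
\[
F(x,z):=f(x)+W(z)+\sum_{J\text{ leaf}}\one\{t\in J\}\,\{f^\circ(x)-f(x)\}\,\{1-\chi(z-\zeta_J)\}\,.
\]
By the preceding paragraph, $F$ is smooth and its gradient is $L_0$-Lipschitz with $L_0:=CA^2$.

In both cases the target is $\pi\propto\exp(-\beta F)$, for some $\beta>0$, and we write $D\in\{n+1,n+4\}$ for its dimension.

\paragraph{Initialization.} Let $\cM_0$ consist of the points whose mark is at most that of the root basin. This set is deterministic. Let $F_0:=f_{\cM_0}$ in the plain case, and $F_0:=f_{\cM_0}+W$ in the gated case. The function $F_0$ grows at least linearly at infinity. Every other marked point lies in the root basin and has mark at most $T$, so $F_0-2T\le F\le F_0$. Hence $\pi$ is well defined, and the deterministic law $\mu_0\propto\exp(-\beta F_0)$ satisfies
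\begin{equation}\label{eq:init}
\D\mu_0/\D\pi\le\exp(2\beta T)\,.
\end{equation}

\begin{lemma}\label{lem:forced}
Let $\beta\ge800L_0D$, and let $\mu$ be a probability measure. Then
\[
\mu(x\notin\cT)\le
\begin{cases}
400\,\FI(\mu\mmid\pi)/\beta^2+e^{-\beta/(1600L_0)}&\text{for the plain instance,}\\[2pt]
C_0N\,\{\FI(\mu\mmid\pi)+e^{-\beta/(1600L_0)}\}&\text{for the gated instance,}
\end{cases}
\]
where $C_0\ge1$ is universal.
\end{lemma}

\begin{proof}
Let $\mathcal G:=\{\norm{\nabla F}\ge1/10\}$. Lemma~\ref{lem:tail}, with $L=\beta L_0$ and $r=\beta/10$, gives
\begin{equation}\label{eq:steep}
\mu(\mathcal G)\le400\,\FI(\mu\mmid\pi)/\beta^2+e^{-\beta/(1600L_0)}\,.
\end{equation}
With Lemma~\ref{lem:nocrit}, this settles the plain case.

In the gated case, let $x\notin\cT$. If $t$ is in no leaf, or if $t$ is in a leaf $J$ and $\norm{z-\zeta_J}\le1$, then $\nabla_xF=\nabla f$ and so $(x,z)\in\mathcal G$. If $\norm z\ge\varrho+2$, then $\norm{\nabla_zF}=1$, and again $(x,z)\in\mathcal G$. It remains to bound the mass of the points with $x\notin\cT$, $t$ in a leaf $J$, and $\norm{z-\zeta_J}\le2\varrho+2$.

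Fix such an $x$. The function $U:=\beta F(x,\cdot)$ is non-decreasing along rays from $\zeta_J$, because $f^\circ\ge f$ and because the convex function $W$ is minimized at $\zeta_J$. Let $\psi$ be smooth and compactly supported, and restrict $\psi$ and $U$ to one such ray. For $\frac12\le r_0\le1\le r$, Cauchy--Schwarz and $\int_{1/2}^\infty s^{-2}\,\D s=2$ give
\[
\psi(r)^2\le2\psi(r_0)^2+4\int_{r_0}^r\psi'(s)^2s^2\,\D s\,.
\]
By the monotonicity of $U$,
\[
\psi(r)^2e^{-U(r)}\le8\,\psi(r_0)^2r_0^2\,e^{-U(r_0)}+4\int_0^\infty\psi'(s)^2s^2e^{-U(s)}\,\D s\,.
\]
Average over $r_0$, and integrate against $r^2\,\D r$ and over directions. Since $\varrho^3=160N$, we get
\[
\int_{B(\zeta_J,2\varrho+2)}\psi^2e^{-U}\le CN\,\Bigl\{\int_{B(\zeta_J,1)}\psi^2e^{-U}+\int_{\R^3}\norm{\nabla_z\psi}^2e^{-U}\Bigr\}\,.
\]
Now integrate over these $x$, and let $\psi\to\sqrt{\D\mu/\D\pi}$ in $H^1(\pi)$. The remaining mass is at most $CN\,\{\mu(\mathcal G)+\FI(\mu\mmid\pi)\}$, and we conclude by~\eqref{eq:steep}.
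\end{proof}

\subsection{The terminal ball is hard to find}

\begin{lemma}\label{lem:hiding}
Assume that $N\,(160A^{-1/8})^{n-9}\le1$. For either instance, a randomized algorithm that makes at most $NM/20$ queries to $(F,\nabla F)$ outputs a point with $x\in\cT$ with probability at most $1/5$. The probability is over both the instance and the algorithm.
\end{lemma}

\begin{proof}
Count the output as a last query, so that there are at most $NM/10$ queries. As is usual for such bounds~\cite{CDHS}, we compare the true run with a run on a truncated instance. We use one truncation for each leaf, and then average over the leaves.

Fix a leaf $J_0$, and let $J_0\subset J_1\subset\dots\subset J_{k_\star}$ be the blocks containing it, with $J_k=[a_k,b_k)$. Put $\sigma:=a_0+3m_0$ and $\sigma_k:=b_k-3m_k$, so that $\sigma_{k_\star}=T^\star$. Let the \emph{past} $\mathcal P$ be generated by the $\xi_J$ for blocks that start at or before $a_0$, and by the $\xi_J'$ and $\zeta_J$ for blocks that end at or before $a_0$. The past determines the set $\cM_-$ of points with marks at most $\sigma$.

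For $k\ge1$, let $\mathcal N_k$ be the closed $w_k$-neighborhood of the points with marks in $[\sigma_{k-1},\sigma_k]$. These points are inside $J_k$, so all points of $\mathcal N_k$ have times in $J_k$. Call a query a \emph{hit of level $k\ge1$} if $x\in\mathcal N_k$. Call it a \emph{hit of level $0$} if $t\in J_0$ and, in the gated case, also $\norm{z-\zeta_{J_0}}\le2$.

\emph{Step 1: hits are unlikely.} We claim that for each fixed $x=(t,y)$ and each $k\ge1$,
\begin{equation}\label{eq:hit}
\Pr(x\in\mathcal N_k\mid\mathcal P)\le(160E_k^{-1/8})^n\,.
\end{equation}
Let $t^*$ be the point of $[\sigma_{k-1},\sigma_k]$ nearest to $t$. Call a child of $J_k$ \emph{later} if it comes after $J_{k-1}$. If $x$ is within $w_k$ of a path point with mark in $[\sigma_{k-1},\sigma_k]$, then $\norm{y-\bar\gamma(t^*)}\le2w_k$. All other points with such marks lie in the basins of later children. If $x$ is within $w_k$ of the basin of a later child $J=[a,b)$, then $t^*=t\in[a+m_{k-1},b)$ and $\norm{y-c_J}\le2\rho_{k-1}$. There are two cases, and which one occurs is deterministic.
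\begin{itemize}
\item Suppose that $t^*\in[a+m_{k-1},b)$ for a later child $J=[a,b)$. By~\eqref{eq:near}, $x\in\mathcal N_k$ implies $\norm{y-c_J}\le2\rho_{k-1}$. Since $\xi_J$ is independent of $\mathcal P$, this has conditional probability at most $(8\rho_{k-1}/\rho_k)^n=(8E_k^{-1/8})^n$.
\item Otherwise, $x\in\mathcal N_k$ implies $\norm{y-\bar\gamma(t^*)}\le2w_k$, and $\bar\gamma(t^*)=(1-\lambda)\,e_J+\lambda c'$ for a deterministic $\lambda\in[0,1]$. Here $J$ is $J_{k-1}$ or a later child, and $c'$ is the center of the next child, or $e_{J_k}$ if there is none. So $\bar\gamma(t^*)$ involves two uniform vectors that are not in the past, with coefficients $\frac14(1-\lambda)\rho_{k-1}$ and $\frac14\lambda\rho_k$. One of these coefficients is at least $\rho_{k-1}/8$. Conditioning on all variables except that vector bounds the probability by $(16w_k/\rho_{k-1})^n=(160E_k^{-1/8})^n$.
\end{itemize}
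This proves~\eqref{eq:hit}. In the gated case, a fixed query is a hit of level $0$ with conditional probability at most $(2/\varrho)^3=1/(20N)$.

\emph{Step 2: without a hit, the answer is determined by the past.} Consider a query that is not a hit. By Lemma~\ref{lem:local}(a), no point with mark at least $\sigma_0$ is visible from $x$, for either $\cM$ or $\cM^\circ$. Also, the gap of a leaf is visible only from times in that leaf. Write $\equiv$ for equality of values and gradients at the query point. By Lemma~\ref{lem:local}(b), we have $f^\circ\equiv f_{\cM^\circ\cap\cM_-}$, and if $t\notin J_0$ we also have $f\equiv f_{\cM_-}$. This settles the plain case, and the gated case for $t<a_0$.

In the gated case with $t\in J_0$, the door is missed, so $F\equiv f^\circ+W$. With $t\ge b_0$, no gap point at all is visible for $\cM$, so $f\equiv f^\circ$ and again $F\equiv f^\circ+W$. Thus there is a $\mathcal P$-measurable oracle that agrees with the true one at every query that is not a hit.

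\emph{Step 3: comparison of the runs.} Run the algorithm against this oracle, with the same internal randomness, and call this the \emph{null run}. Its queries are determined by $\mathcal P$ and the internal randomness. Let $\sB$ be the event that, for some $k\ge0$, one of the first $NM_k-1$ null queries with time in $J_k$ is a hit of level $k$. In the plain case there are no such queries for $k=0$. By Step 1, the hypothesis and $M_k\le E_k$,
\[
\Pr(\sB)\le\frac1{20}+\sum_{k\ge1}NE_k\,(160E_k^{-1/8})^n\le\frac1{20}+160^9\sum_{k\ge1}E_k^{-1/8}\le\frac1{10}\,.
\]

Call a block of level $k$ \emph{heavy} if at least $NM_k$ queries of the true run have their time in it. Suppose that the true output has $x\in\cT$. Since $\cT\subseteq\mathcal N_{k_\star}$, the true run contains a hit. The two runs make the same queries up to and including the first hit. If that hit has level $k$, then either $\sB$ occurs or $J_k$ is heavy. Therefore
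\[
\Pr(\text{the output has }x\in\cT)\le\tfrac1{10}+\Pr(J_0\text{ is contained in a heavy block})\,.
\]
The maximal heavy blocks are disjoint, and each receives at least $N$ queries per leaf. So on every run, at most $M/10$ leaves are contained in heavy blocks. Averaging the last display over $J_0$ completes the proof.
\end{proof}

\subsection{Choice of parameters}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We always take $T:=K_0/(2\beta)$, so that $\mu_0$ is admissible by~\eqref{eq:init}. Since $\mu_0$ is deterministic, samples from it count as internal randomness. The potential $\beta F$ has smoothness $\beta L_0$, so after rescaling the required accuracy is $\eps':=\beta L_0\,\eps/L$. If Lemma~\ref{lem:forced} shows that $\FI\le\eps'$ forces $\mu(x\in\cT)\ge1/2$ on every instance, then Lemma~\ref{lem:hiding} and~\eqref{eq:leaves} give
\begin{equation}\label{eq:final}
\sQ\ge\frac{NM}{20}\ge\frac{NK_0}{40\beta A^2}\,.
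\end{equation}

(i) By monotonicity in $\eps$, we may assume that $\eps\ge8L$. Take the plain instance with $n=9$, $A=A_0$ and $\beta=2000\,\eps/L$. Then $\beta\ge800L_0D$ and $\eps'=\beta^2/1000$, so Lemma~\ref{lem:forced} gives $\mu(x\notin\cT)\le0.4+e^{-5}<1/2$. The assumption on $K_0$ ensures $T\ge20A^2$, and~\eqref{eq:final} gives the claim.

(ii) Take the gated instance with
\[
n:=\min\{d-4,\,10+\lfloor\ell\rfloor\}\,,\qquad A:=A_0\,e^{8\ell/(n-9)}\,,\qquad\beta:=C_1L_0\ell\,,\qquad N:=\Bigl\lfloor\frac1{4C_0\eps'}\Bigr\rfloor\,,
\]
where $C_1$ is a large universal constant. Then $D\le\min\{d,15\ell\}$. Also $\ell/(n-9)\le1+14\ell/d$, so $A\le Ce^{C\ell/d}$.

If $N=0$, then $L/\eps\le C\ell A^4$, and the claim follows from part (i) at accuracy $L$. Suppose that $N\ge1$. We have $N\le L/\eps\le e^\ell$ and $160A^{-1/8}\le e^{-\ell/(n-9)}$, so the hypothesis of Lemma~\ref{lem:hiding} holds. For large $C_1$ we have $\beta\ge800L_0D$, and Lemma~\ref{lem:forced} gives
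\[
\mu(x\notin\cT)\le\tfrac14+C_0\,e^{\ell-C_1\ell/1600}\le\tfrac12\,.
\]
The condition $T\ge20A^2$ holds once $K_0\ge C\ell A^4$. Finally,~\eqref{eq:final} yields
\[
\sQ\ge\frac{c\,LK_0}{\eps\,\beta^2L_0A^2}\ge\frac{c\,LK_0}{\eps\,\ell^2A^8}\,,
\]
which is the claim.
\end{proof}

\section{Proofs for the applications}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
Take the plain instance with $n=9$ and $A=A_0$, and ignore any further coordinates. A mark is at most $T$ and at most the time of its point. So at $u=(t,y)$ we have $g(u)\ge\max\{t-2T,-t-2\}\ge-T-1$, and hence $f\ge-T-1$. The marked point $(0,0)$ gives $g(u)\le t+\frac12\norm u^2$, whence $f(0)\le1$. Thus $f(0)-\inf f\le2T$.

Let $\lambda:=200\,\eps/L$ and $T:=\Delta/(2\lambda)$. The function $x\mapsto\lambda f(x\sqrt{L/(2\lambda)})$ has $L$-Lipschitz gradient and initial gap at most $\Delta$. By Lemma~\ref{lem:nocrit}, its squared gradient norm exceeds $\eps$ outside the rescaled terminal ball. By Lemma~\ref{lem:hiding} and~\eqref{eq:leaves}, the algorithm needs at least $T/(20A_0^2)=cL\Delta/\eps$ queries.
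\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:polylog}]
Let $I\preceq\nabla^2V\preceq2I$ and $\nabla V(0)=0$, so that $L=2$. Then $\KL(\mathcal N(0,I/2)\mmid\pi)\le d$, and the log-Sobolev inequality gives $\KL\le\FI/2$. A run with parameters $K_0$ and $\eps=LK_0/50$ therefore lowers the KL bound from $K_0$ to $K_0/50$.

Chain such runs with $K_0=50^j$ for $j=\lceil\log_{50}d\rceil,\dots,1,0$, feeding each output to the next run. By Pinsker's inequality, the final law is within total variation $1/10$ of $\pi$. By (F3), one of these $O(\ln d)$ runs needs $\exp(c\ln^{1/3}d)$ queries, after decreasing $c$.
\end{proof}

\end{document}
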